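# Asymptotically Optimal Triangulation of Non-convex Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how well a closed surface $M\subset\mathbb R^3$ can be approximated in Hausdorff distance by an inscribed polyhedron with $n$ vertices, when its Gaussian curvature $K$ may change sign. For every analytic surface, and for a generic $C^3$ surface, the least distance is asymptotic to
$$\frac1n\Big(\frac1{\sqrt{27}}\int_{K>0}\sqrt K\,dA+\frac1{\sqrt{80}}\int_{K<0}\sqrt{|K|}\,dA\Big).$$
This extends Fejes Tóth's formula for convex surfaces, and it needs no condition on the size or shape of the faces. Single triangles can be much more efficient than the formula predicts. We show that these gains cancel in a closed mesh, by straightening the mesh in asymptotic coordinates. The formula can fail by an arbitrarily large factor on smooth surfaces with a ruled piece. For a typical non-convex $C^2$ surface, $n$ times the least distance has no limit.

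**AMS subject classifications.** Primary 41A25, 65D18; Secondary 52A27, 53A05, 65N50

**Key words.** Polyhedral approximation, Hausdorff distance, negative curvature, asymptotic coordinates, anisotropic meshes.

## 1. Introduction

Smooth surfaces are routinely replaced by triangle meshes in geometric modelling and in numerical analysis. A basic question is how much accuracy a given number of vertices can buy. Let $\delta_n(M)$ be the least Hausdorff distance between a closed surface $M$ and an inscribed polyhedron with at most $n$ vertices. The study of this quantity goes back to Fejes Tóth [10], who found that $n\delta_n(M)\to27^{-1/2}\int_M\sqrt K\,dA$ for convex surfaces. Complete proofs, valid in all dimensions, are due to Schneider [16], Gruber [11] and Böröczky [5]. The last of these covers all convex $C^2$ surfaces.

Surfaces with negative curvature are less well understood. Fejes Tóth expected the order $n^{-2}$ for a piece of a one-sheeted hyperboloid, and this was refuted by Vegter and Wintraecken [17]. The best interpolating triangles for a quadratic saddle were found by Pottmann et al. [15]; see [1, 6] for vertices off the saddle. For general manifolds, Clarkson [7] showed under additional conditions that $\int\sqrt{|K|}$ governs the error up to constant factors.

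The closest results concern functions on planar domains. Babenko, Babenko, Ligun and Shumeiko [2] and Mirebeau [13] obtained exact constants for sequences of triangulations with $m$ triangles whose diameters are all $O(m^{-1/2})$. This restriction was removed in [3] when the Hessian determinant is nonnegative. To our knowledge, the existence and the value of $\lim n\delta_n(M)$ have remained open for non-convex closed surfaces, even for a torus of revolution.

The restriction on diameters hides a real difficulty. Near a saddle point, a face with error $\varepsilon$ can have length $\varepsilon^{1/3}$ and width $\varepsilon^{2/3}$. On such a face the cubic Taylor terms are as large as the quadratic ones. They allow triangles whose area exceeds the optimum for the osculating quadric by 74 percent (Remark 5.1). The sharp lower bound therefore cannot be obtained by bounding the area of each face.

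We instead write the vertices in asymptotic coordinates and join them by straight segments there. The new triangles still cover the same region, and each of them obeys the area bound for the quadric. Together with a matching construction, this proves the formula in the abstract whenever almost no saddle point is flecnodal (Theorem 5.5). The hypothesis holds for all closed analytic surfaces and for generic $C^3$ surfaces. Curvilinear coordinates adapted to the Hessian were used by D'Azevedo [8] to generate meshes. Here they serve to bound all meshes from below.

Section 2 recalls the geometric background and the quadratic case. Section 3 defines the classes of meshes and states our assumption. Section 4 constructs the polyhedra, and Section 5 proves that they are asymptotically optimal. Section 6 applies the analysis to the interpolation of functions. Section 7 treats the torus and shows that the hypotheses cannot be omitted. Appendix A verifies the assumption for analytic and for generic surfaces.

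## 2. Background

Throughout, $M\subset\mathbb R^3$ is a compact, connected, embedded surface without boundary, of class $C^2$ at least. Its unit normal is $\nu$. For a symmetric bilinear form $b$ on $\mathbb R^2$, put $q_b(z)=\frac12b(z,z)$ and
$$
\lambda(b)=\begin{cases}\sqrt{\det b/27},&\det b\ge0,\\ \sqrt{-\det b/80},&\det b<0.\end{cases}
$$
If $r$ is a local parametrization and $b=\nu\cdot D^2r$ is the second fundamental form, then $d\mu=\lambda(b(z))\,dz$ does not depend on $r$. Its total mass is $\Lambda=\Lambda_++\Lambda_-$, where
$$
\Lambda_+=\frac1{\sqrt{27}}\int_{K>0}\sqrt K\,dA,\qquad \Lambda_-=\frac1{\sqrt{80}}\int_{K<0}\sqrt{|K|}\,dA .
$$
Since the curvatures are bounded,
$$
\operatorname{dist}(p+v,M)\le|v\cdot\nu(p)|+C|v|^2\qquad(p\in M,\ v\in\mathbb R^3).\tag{2.1}
$$

A point $p$ of a $C^3$ surface is *flecnodal* if $\operatorname{dist}(p+sv,M)=o(|s|^3)$ for some unit vector $v$. For the graph of a function $f$, this means that
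$$D^2f(z)(d,d)=D^3f(z)(d,d,d)=0\quad\text{for some }d\ne0 .$$
We call $p$ *regular* if $K(p)\neq0$ and $p$ is not flecnodal. The regular points form an open set that contains $\{K>0\}$.

Let $T$ be a possibly degenerate planar triangle with vertices $z_1,z_2,z_3$ and area $|T|$. The error of linear interpolation on $T$ is
$$
\operatorname{err}(f,T)=\max\Big\{\Big|f\Big(\sum\alpha_iz_i\Big)-\sum\alpha_if(z_i)\Big|:\ \alpha_i\ge0,\ \sum\alpha_i=1\Big\}.
$$
On an edge with vector $d$, the error of $q_b$ is $|b(d,d)|/8$. If $b$ is indefinite, the error on $T$ is attained on an edge, because $q_b$ is affine along lines in a null direction. The next lemma is known [9, 15, 1]. We include its short proof.

**Lemma 2.1.**

(a) *If $b$ is definite, then $\lambda(b)|T|\le\frac12\operatorname{err}(q_b,T)$.*

(b) *If all three edge vectors $(p,q)$ of $T$ satisfy $|pq|\le4\varepsilon$, then $|T|\le2\sqrt5\,\varepsilon$.*

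*Proof.* (a) We may assume that $b$ is the Euclidean product. Let $c$ and $R$ be the centre and radius of the smallest disc containing $T$. For $z=\sum\alpha_iz_i$,
$$\sum\alpha_i|z_i|^2-|z|^2=\sum\alpha_i|z_i-c|^2-|z-c|^2\le R^2 .$$
Equality occurs, since $c$ is a convex combination of vertices on the boundary of the disc. Hence $\operatorname{err}(q_b,T)=R^2/2$, while $|T|\le\sqrt{27}R^2/4$.

(b) Put $k_i=p_iq_i$ for the three edges. The edge vectors sum to zero, so
$$4|T|^2=(p_1q_2-p_2q_1)^2=k_1^2+k_2^2+k_3^2-2(k_1k_2+k_2k_3+k_3k_1).$$
The right side is convex in each $k_i$. Its maximum on $[-4\varepsilon,4\varepsilon]^3$ is therefore attained at a corner, and it equals $80\varepsilon^2$. ∎

We also use two theorems of Whitehead [14, Theorems 10.6 and 8.8].

- **(W1)** A closed $C^k$ surface $M$, $2\le k\le\infty$, has a $C^k$ triangulation. That is, there are a finite simplicial complex $X$ and a homeomorphism $r:X\to M$ that is a $C^k$ immersion on each closed face.
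- **(W2)** For such an $r$ there is a $\delta>0$ with the following property. Suppose that a continuous map $X\to\mathbb R^3$ is affine on the faces of a subdivision, and that on these faces its values and first derivatives are within $\delta$ of those of $r$. Then this map is an embedding.

## 3. Meshes Inscribed in a Surface

Table 1 lists the notation used most often.

**Table 1.** Notation.

| Notation | Meaning |
|---|---|
| $\mu$, $\Lambda$ | the measure $\lambda(b)\,dz$ on $M$ and its total mass |
| $\chi$ | the Euler characteristic of $M$ |
| $d_H$ | Hausdorff distance in $\mathbb R^3$ |
| $\delta_n$ | best distance for polyhedra with at most $n$ vertices |
| $\delta_m^*$ | best distance for closed meshes with at most $m$ faces |
| $Q_e$ | the parallelogram spanned by a basis $e=(e_1,e_2)$ |
| $\alpha\lesssim\beta$ | $\alpha\le C\beta$, with $C$ independent of the mesh and the tolerance |

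**Definition 3.1.** An *inscribed polyhedron* is a finite geometric simplicial complex in $\mathbb R^3$ that is homeomorphic to $M$ and has its vertices on $M$. We write $\delta_n(M)$ for the infimum of $d_H(P,M)$ over inscribed polyhedra $P$ with at most $n$ vertices.

The lower bound will hold in a much larger class.

**Definition 3.2.** A *closed mesh* is a finite nonempty family of oriented triangles with vertices on $M$ whose oriented edges cancel in pairs. The triangles, called faces, may be degenerate and may cross each other. We write $\delta_m^*(M)$ for the infimum of $d_H(P,M)$, where $P$ is the union of the faces of a closed mesh with at most $m$ faces.

The surface $M$ is orientable. By Euler's formula, an inscribed polyhedron with $n$ vertices is a closed mesh with $2n-2\chi$ faces. Hence
$$\delta^*_{2n-2\chi}(M)\le\delta_n(M).\tag{3.1}$$

**Assumption 3.3.** The surface $M$ is of class $C^3$, and its flecnodal points with $K<0$ form a set of area zero.

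The following lemma is proved in Appendix A.

**Lemma 3.4.** *Every closed real-analytic surface satisfies Assumption 3.3. For $3\le k\le\infty$, so does a residual set of $C^k$ embeddings of any closed connected orientable surface in $\mathbb R^3$.*

## 4. Construction of the Polyhedra

We tile small patches by lattices adapted to the second fundamental form, following the patching strategy of [4, 2, 13]. The seams require care, because on a saddle the subdivision of a triangle can increase its error. We therefore control the transitional triangles together with the lattice triangles.

For a basis $e=(e_1,e_2)$, let $\mathcal T(e)$ consist of the following triangles:

- the two halves of $Q_e$ cut along the diagonal from $0$ to $e_1+e_2$;
- the triangles with apex at the centre of $Q_e$ whose base is a side of $Q_e$, or a segment of a side that is at most half as long as that side.

Put $E(f,e)=\sup_{T\in\mathcal T(e)}\operatorname{err}(f,T)$. The quantity $E(q_b,e)$ is a seminorm of the matrix $(b(e_i,e_j))$, so it is continuous in $(b,e)$.

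**Lemma 4.1.** *For every symmetric form $b$ and every $\eta>0$ there is a basis $e$ of rational vectors such that*
$$E(q_b,e)<1,\qquad |Q_e|^{-1}<\lambda(b)+\eta .\tag{4.1}$$

*Proof.* Write $d=se_1+te_2$.

If $b$ is definite, choose $e$ with $b(d,d)=\pm6(s^2-st+t^2)$. The two halves of $Q_e$ are equilateral for $\pm b$ and have error $1$. Every other member of $\mathcal T(e)$ lies in one of the halves, so its smallest enclosing disc and its error are no larger.

If $b$ is indefinite, choose $e$ with $b(d,d)=8(s^2+st-t^2)$. The sides and the diagonal have error $1$. All other edges that occur have $|s|,|t|\le\frac12$, so their error is at most $\frac34$.

The two Gram determinants are $27$ and $-80$. In both cases, therefore, $|Q_e|^{-1}=\lambda(b)$.

If $b$ is degenerate, choose $e_1$ with $|b(e_1,e_1)|\le1$ and take $e_2$ very long in the kernel of $b$.

In all cases, a slight contraction of $e$ followed by a rational approximation gives (4.1). ∎

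Fix $r:X\to M$ as in (W1). Identify each face of $X$ with the triangle $\{z_1,z_2\ge0,\ z_1+z_2\le1\}$, and put $b(z)=\nu\cdot D^2r(z)$ there.

**Algorithm 1.** Let $\eta>0$ be given.

1. Divide each face of $X$ uniformly into $N_0^2$ closed triangles $\sigma$, called patches. Take $N_0$ so large that each $\sigma$ has a rational basis $e_\sigma$ satisfying (4.1) for all $b(z)$, $z\in\sigma$. This is possible by Lemma 4.1, continuity and compactness.
2. Fix an integer $L$ such that $\max\|b\|\le L^2/2$ and all basis vectors have length at least $2\sqrt2/L$. For a large multiple $N$ of $N_0$, put $h=L/N$. Divide each face of $X$ uniformly into $N^2$ fine triangles.
3. For each $\sigma$, tile the plane by the lattice translates of $hQ_{e_\sigma}$. A tile is a *large cell* if it lies in $\sigma$ at distance at least $\sqrt h$ from $\partial\sigma$. The *small cells* are the two-dimensional intersections of the other tiles with the fine triangles in $\sigma$. The corners of all cells are called nodes.
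4. If a large cell has only its four corners as nodes, cut it along the diagonal used in $\mathcal T(e_\sigma)$. In every other cell, join the mean of its corners to all nodes on its boundary.
5. Let $r_h$ be the piecewise linear interpolant of $r$ on this triangulation, and put $P_h=r_h(X)$.

**Theorem 4.2.** *Every closed $C^2$ surface satisfies $\limsup_{n\to\infty} n\delta_n(M)\le\Lambda$.*

*Proof.* We let $h\to0$ with $\eta$, $N_0$ and $L$ fixed.

*Embedding.* The cells are convex polygons, and adjacent cells use the same nodes on their common boundary. Step 4 therefore gives a conforming triangulation of $X$.

Multiply the coordinates by $N$. The fine triangles then have integer vertices, and the tiles come from finitely many fixed rational lattices. Each cell has at most seven corners. Hence all vertices have rational coordinates with a common denominator independent of $N$.

In the original coordinates, it follows that all triangles have diameter $\lesssim h$ and area $\gtrsim h^2$. Thus $r_h-r=O(h^2)$ and $Dr_h-Dr=O(h)$. By (W2), $P_h$ is an inscribed polyhedron for small $h$.

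*Number of vertices.* Every cell that is not cut along its diagonal lies within $O(\sqrt h)$ of a patch boundary. Such cells contain $O(h^{-3/2})$ triangles in total. Each remaining cell contains two triangles. By Euler's formula and (4.1), the number of vertices is at most
$$
h^{-2}\sum_\sigma\frac{|\sigma|}{|Q_{e_\sigma}|}+O(h^{-3/2})\le h^{-2}\big(\Lambda+\eta|X|+o(1)\big),\tag{4.2}
$$
where $|X|$ is the total parameter area.

*Distance.* Let $z$ lie in a triangle $T$. Taylor expansion at $z$ and (2.1) give, uniformly,
$$
\operatorname{dist}(r_h(z),M)\le\operatorname{err}(q_{b(z)},T)+o(h^2).\tag{4.3}
$$
If $T$ lies in a small cell, its diameter is at most $\sqrt2h/L$. The error on the right is then at most $\|b\|h^2/L^2\le h^2/2$.

Now consider a side of a large cell. If it borders another large cell, it is undivided. Otherwise it is divided into pieces of length at most $\sqrt2h/L$, which is at most half its length. Every triangle in a large cell is therefore a translate of a member of $h\mathcal T(e_\sigma)$. By (4.1) and compactness, its error is at most $\theta h^2$ with a fixed $\theta<1$.

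Hence $P_h$ lies within $h^2$ of $M$ for small $h$. Let $\pi$ be the nearest point projection onto $M$. The map $\pi\circ r_h$ is homotopic to the homeomorphism $r$, so it is onto. This gives $d_H(P_h,M)\le h^2$.

The ratio of successive values of $h$ tends to $1$. Therefore (4.2) yields $\limsup n\delta_n\le\Lambda+\eta|X|$, and we let $\eta\to0$. ∎

## 5. Optimality Analysis

In this section $M$ is of class $C^3$. Fix a regular point $p$ and a small $\eta>0$. Choose Euclidean coordinates $(z,t)\in\mathbb R^2\times\mathbb R$ with origin $p$ and horizontal tangent plane. Let $D_\rho$ be the open disc of radius $\rho$, and put $Z_\rho=\overline D_\rho\times[-\rho,\rho]$.

For small $\rho$, the set $M\cap Z_{3\rho}$ is the graph of a $C^3$ function $f$ on $\overline D_{3\rho}$ with $|\nabla f|\le\eta$. Since $p$ is not flecnodal, we can also arrange that
$$
|D^2f(z)(d,d)|+|D^3f(z)(d,d,d)|\ge c_0>0\qquad(z\in \overline D_{3\rho},\ |d|=1).\tag{5.1}
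$$
Put $b_0=D^2f(0)$ and $\lambda_0=\lambda(b_0)>0$. We take $\rho$ so small that $\lambda(D^2f)$ and the density of $\mu$ both lie between $(1-\eta)\lambda_0$ and $(1+\eta)\lambda_0$. We shrink $\rho$ once more, according to the sign of $K(p)$.

If $K(p)>0$, we require $D^2f\ge(1-\eta)b_0>0$, after reversing the $t$-axis if necessary.

If $K(p)<0$, we factor
$$D^2f(z)(d,d)=2\,\omega_1(z)(d)\,\omega_2(z)(d)$$
with linearly independent one-forms $\omega_1,\omega_2$ of class $C^1$. They satisfy
$$|\det(\omega_1,\omega_2)|=\sqrt{-\det D^2f}=\sqrt{80}\,\lambda(D^2f).\tag{5.2}$$
The flow box theorem, applied to the kernel of $\omega_i$, gives a $C^1$ function $u_i$ with $du_i=\gamma_i\omega_i$. Here $\gamma_i$ is continuous, and we normalize $\gamma_i(0)=1$. The map $\Phi=(u_1,u_2)$ gives *asymptotic coordinates*. We require that $\Phi$ be a $C^1$ diffeomorphism on a neighbourhood of $\overline D_{3\rho}$ and that $|\gamma_i-1|\le\eta$ there.

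Below, $\varepsilon\to0$ with these data fixed, and all remainders are uniform in the mesh. We put $\varepsilon'=(1+\eta)\varepsilon$. For a set in $\mathbb R^3$, a prime denotes its projection to the $z$-plane. We first bound the length of a face.

**Lemma 5.1.** *Let $T$ be a triangle with vertices on $M$ that meets $Z_\rho$ and lies within $\varepsilon$ of $M$. For small $\varepsilon$,*
$$T\subset Z_{2\rho},\qquad\operatorname{diam}T\lesssim\varepsilon^{1/3},\qquad\operatorname{err}(f,T')\le\varepsilon'.$$

*Proof.* Every $(z,t)\in T\cap Z_{2\rho}$ is within $\varepsilon$ of the graph of $f$, so $|t-f(z)|\le\varepsilon'$.

Suppose that a segment in $T\cap Z_{2\rho}$ has a projection of length $\ell=C_1\varepsilon^{1/3}\le1$ and unit direction $d$. On this projection, the cubic Taylor polynomial of $f$ is within $\varepsilon'+o(\ell^3)$ of an affine function. All norms on the cubic polynomials on $[0,1]$ are equivalent. Hence, with an absolute constant $C_0$,
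$$c_0\ell^3\le|D^2f(d,d)|\ell^2+|D^3f(d,d,d)|\ell^3\le C_0\big(\varepsilon'+o(\ell^3)\big).$$
This is impossible if $C_1$ is large and $\varepsilon$ is small.

Every segment in $T\cap Z_{2\rho}$ thus has horizontal extent less than $\ell$, and vertical extent at most $\eta\ell+2\varepsilon'$. A segment of $T$ that starts in $Z_\rho$ cannot reach $\partial Z_{2\rho}$. All three assertions follow. ∎

**Remark 5.1.** Faces of length $\varepsilon^{1/3}$ can violate the quadratic area bound. Take $f=xy+x^3$, whose graph is Cayley's ruled cubic and whose Hessian determinant is $-1$. The triangle with vertices $(\pm a,0)$ and $(0,3a^2)$ has area $3a^3$.

For $a=1$ the error is $x^3-x$ on the base and $\pm|x|(1-|x|)(2-|x|)$ on the other two sides. Since $f$ is affine in $y$, scaling shows that the error on the triangle is $2a^3/\sqrt{27}$. The ratio of area to error is $9\sqrt3/2\approx7.79$, compared with at most $2\sqrt5\approx4.47$ for $xy$.

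Such triangles exist near every regular saddle point. Indeed, in suitable linear coordinates, $a^{-3}f(ax,a^2y)\to xy+cx^3$ with $c\ne0$.

The next lemma shows that this excess disappears in asymptotic coordinates. Let $T^\Phi$ be the straight triangle whose vertices are the images under $\Phi$ of the vertices of $T'$.

**Lemma 5.2.** *If $K(p)<0$ and $T$ is as in Lemma 5.1, then*
$$|T^\Phi|\le2\sqrt5\,(1+\eta)^2\varepsilon'+o(\varepsilon).$$

*Proof.* Write an edge of $T'$ as $z_0+sd$, $|s|\le\frac12$, and put $a_i(s)=\omega_i(z_0+sd)(d)$. At the midpoint the cubic terms cancel:
$$
\tfrac12\big(f(z_0+\tfrac d2)+f(z_0-\tfrac d2)\big)-f(z_0)=\tfrac18D^2f(z_0)(d,d)+o(|d|^3)=\tfrac14a_1(0)a_2(0)+o(|d|^3).
$$
Since $|d|^3\lesssim\varepsilon$, we obtain $|a_1(0)a_2(0)|\le4\varepsilon'+o(\varepsilon)$.

The forms $\omega_i$ are $C^1$, so
$$a_i(s)=a_i(0)+s\,\dot a_i(0)+o(|d|^2),\qquad a_i(0)=O(|d|),\qquad \dot a_i(0)=O(|d|^2).$$
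Let $\bar\gamma_i$ be the mean of $\gamma_i$ on the edge. Continuity gives $\int_{-1/2}^{1/2} s\,\gamma_i(z_0+sd)\,ds=o(1)$. The increment of $u_i$ along the edge is therefore
$$\Delta u_i=\int_{-1/2}^{1/2}\gamma_i(z_0+sd)\,a_i(s)\,ds=\bar\gamma_i\,a_i(0)+o(|d|^2).$$
Consequently
$$|\Delta u_1\Delta u_2|=\bar\gamma_1\bar\gamma_2|a_1(0)a_2(0)|+o(|d|^3)\le4(1+\eta)^2\varepsilon'+o(\varepsilon).$$
This holds for all three edges, so Lemma 2.1(b) applies to $T^\Phi$. ∎

A closed mesh near $M$ need not have degree one over $M$. It can, for instance, consist of two oppositely oriented sheets joined around tiny holes. To cover this case we show that a single face never gains a factor of two.

**Lemma 5.3.** *If $K(p)<0$ and $T$ is as in Lemma 5.1, then $(1-\eta)\lambda_0|T'|\le\varepsilon'$ for small $\varepsilon$.*

*Proof.* We may assume $|T'|>0$. Let $z_1$ be a vertex of $T'$, and use the affine coordinates $x=\omega_1(z_1)(z-z_1)$ and $y=\omega_2(z_1)(z-z_1)$. Let $\hat T$ be the image of $T'$. By (5.2),
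$$|\hat T|\ge\sqrt{80}\,(1-\eta)\lambda_0|T'|.$$

On $\hat T$, the function $f$ is the sum of an affine function, the product $xy$, a cubic form with bounded coefficients, and $o(\varepsilon)$. The cubic form is $O(\varepsilon)$ there. Hence $xy$ is within $O(\varepsilon)$ of an affine function, and $|xy|\lesssim\varepsilon$ on the convex set $\hat T-\hat T$.

Let $w_x$ and $w_y$ be the widths of $\hat T$ in the two coordinates. Choose $d_1,d_2\in\hat T-\hat T$ with $x(d_1)=w_x$ and $y(d_2)=w_y$. If $|y(d_1)|\ge w_y/2$ or $|x(d_2)|\ge w_x/2$, then $w_xw_y\lesssim\varepsilon$. Otherwise $(d_1+d_2)/2$ has coordinates at least $w_x/4$ and $w_y/4$, which gives the same conclusion.

By symmetry we may assume $w_y\lesssim\varepsilon^{1/2}$. Every cubic monomial containing $y$ is then $o(\varepsilon)$. Thus, for some $c\in\mathbb R$,
$$\varepsilon'':=\operatorname{err}(xy+cx^3,\hat T)\le\varepsilon'+o(\varepsilon).$$

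Put $u=y+\frac32cx^2$. Along an edge parametrized by $s\in[-1,1]$, the signed interpolation error of $xy+cx^3$ is exactly
$$(s^2-1)\Big(\tfrac14\Delta x\,\Delta u+\tfrac18c(\Delta x)^3s\Big).$$
Its even and odd parts are each bounded by $\varepsilon''$. Hence
$$|\Delta x\,\Delta u|\le4\varepsilon'',\qquad|c||\Delta x|^3\le12\sqrt3\,\varepsilon''.$$
By Lemma 2.1(b), the straight triangle with vertices $(x_i,u_i)$ has area at most $2\sqrt5\,\varepsilon''$. Its signed area differs from that of $\hat T$ by a Vandermonde term of size
$$\tfrac34|c|\,|(x_1-x_2)(x_2-x_3)(x_3-x_1)|\le\tfrac3{16}|c|w_x^3\le\tfrac94\sqrt3\,\varepsilon''.$$
Since $2\sqrt5+\frac94\sqrt3<8.4<\sqrt{80}$, the lemma follows. ∎

We can now count the faces near $p$.

**Lemma 5.4.** *Let $A$ be a compact subset of the graph of $f$ over $D_\rho$. For small $\varepsilon$, every closed mesh with $d_H(P,M)\le\varepsilon$ has at least $2(1-C\eta)\mu(A)/\varepsilon$ faces in the $\varepsilon^{1/4}$-neighbourhood of $A$. The constant $C$ is absolute.*

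*Proof.* Let $\mathcal F$ be the family of faces that meet $Z_\rho$. Let $F$ be the number of its members that lie in the stated neighbourhood. By Lemma 5.1, $F$ counts every member of $\mathcal F$ whose projection comes within $O(\varepsilon^{1/3})$ of $A'$.

Each point of $A$ is within $\varepsilon$ of a face, and this face belongs to $\mathcal F$. A point of $A'$ that is not covered by the projections of $\mathcal F$ is therefore within $\varepsilon$ of a projected edge. The set $H$ of such points satisfies
$$|H|\lesssim F\varepsilon^{4/3}.\tag{5.3}$$

*Positive curvature.* If $K(p)>0$, then $f-(1-\eta)q_{b_0}$ is convex. This gives $(1-\eta)\operatorname{err}(q_{b_0},T')\le\varepsilon'$. By Lemma 2.1(a) and (5.3),
$$\lambda_0|A'|\le F\Big(\frac{\varepsilon'}{2(1-\eta)}+O(\varepsilon^{4/3})\Big),$$
which is the assertion.

Now let $K(p)<0$, and let $\Gamma$ be the projection of the cycle $\sum_{T\in\mathcal F}\partial T$. Since the mesh is closed, every edge that survives in this sum also belongs to a face disjoint from $Z_\rho$. Such an edge is vertically within $\varepsilon'$ of the graph, so its projection avoids $\overline D_\rho$. Hence $\Gamma$ has a constant winding number $k$ on $D_\rho$. Off the projected edges, $k$ is the number of projected faces covering a point, counted with orientation.

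*Negative curvature, $k=0$.* Almost every point of $A'\setminus H$ is covered at least twice. Lemma 5.3 and (5.3) give
$$2\lambda_0|A'|\le F\Big(\frac{\varepsilon'}{1-\eta}+O(\varepsilon^{4/3})\Big),$$
which is again the assertion.

*Negative curvature, $k\ne0$.* Let $z\in A'$. Since $\Phi$ is a diffeomorphism on a disc containing $\Gamma$, the cycle $\Phi(\Gamma)$ winds $\pm k$ times around $\Phi(z)$.

Deform each edge of $\Phi(\Gamma)$ linearly to its chord. Points move by $O(\varepsilon^{1/3})$, whereas $\Phi(A')$ has a fixed positive distance from $\Phi(\overline D_{2\rho}\setminus D_\rho)$. The winding number is therefore unchanged. The deformed cycle is $\sum_{T\in\mathcal F}\partial T^\Phi$, so $\Phi(z)$ lies in some $T^\Phi$. This face is counted by $F$, because $\Phi$ is bi-Lipschitz on $\overline D_{2\rho}$.

Thus $F$ straightened triangles cover $\Phi(A')$. By (5.2) and Lemma 5.2,
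$$(1-\eta)^3\sqrt{80}\,\lambda_0|A'|\le|\Phi(A')|\le F\big(2\sqrt5\,(1+\eta)^2\varepsilon'+o(\varepsilon)\big).$$
Since $\sqrt{80}=2\cdot2\sqrt5$, the proof is complete. ∎

The main result follows by adding up the local counts.

**Theorem 5.5.** *Let Assumption 3.3 hold. Then*
$$
\lim_{n\to\infty}n\,\delta_n(M)=\frac12\lim_{m\to\infty}m\,\delta_m^*(M)=\frac1{\sqrt{27}}\int_{K>0}\sqrt K\,dA+\frac1{\sqrt{80}}\int_{K<0}\sqrt{|K|}\,dA .
$$

*Proof.* Fix $\eta>0$. By Assumption 3.3, $\mu$-almost every point is regular. Countably many of the graph neighbourhoods in Lemma 5.4 cover the regular points. By inner regularity of $\mu$, there are finitely many disjoint compact sets $A_j$, each in one such neighbourhood, with $\sum\mu(A_j)\ge\Lambda-\eta$.

For small $\varepsilon$ their $\varepsilon^{1/4}$-neighbourhoods are disjoint. Every closed mesh within Hausdorff distance $\varepsilon$ of $M$ then has at least $2(1-C\eta)(\Lambda-\eta)/\varepsilon$ faces. Letting $\eta\to0$ gives
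$$\liminf_{m\to\infty} m\,\delta_m^*\ge2\Lambda .$$
Both limits now follow from (3.1), Theorem 4.2 and the monotonicity of $\delta_m^*$. ∎

Together with Lemma 3.4, this gives the following.

**Corollary 5.6.** *The formula of Theorem 5.5 holds for every closed real-analytic surface in $\mathbb R^3$. It also holds for a residual set of closed $C^k$ surfaces of each genus, for $3\le k\le\infty$.*

## 6. Application to Piecewise Linear Interpolation

The same analysis removes the diameter restriction of [2, 13] for linear interpolation in the maximum norm, under the analogue of Assumption 3.3.

**Corollary 6.1.** *Let $\Omega$ be a compact polygon and let $f\in C^3(\Omega)$. Suppose that the flecnodal saddle points of the graph of $f$ have area zero. Let $R_m$ be the infimum of $\max_T\operatorname{err}(f,T)$ over all conforming triangulations of $\Omega$ with at most $m$ triangles. Then*
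$$\lim_{m\to\infty}mR_m=2\int_\Omega\lambda(D^2f)\,dz .$$

*Proof.* For the upper bound, run Algorithm 1 on a triangulation of $\Omega$, with $r$ affine on each face and $b=D^2(f\circ r)$. The number of triangles is twice the bound in (4.2), up to lower order terms. The right side of (4.3) now bounds the interpolation error.

For the lower bound, work near an interior regular point and subtract the tangent affine function from $f$. The argument of Lemma 5.1 shows that the triangles meeting $\overline D_\rho$ have diameter $\lesssim\varepsilon^{1/3}$. They cover $D_\rho$ with $k=1$. The proofs of Lemma 5.4 and Theorem 5.5 then apply with $d\mu=\lambda(D^2f)\,dz$. ∎

## 7. Examples

We first evaluate the formula for the torus. The other two examples show that neither the condition on flecnodal points nor the smoothness beyond $C^2$ can be omitted.

### 7.1. Example 1: the torus

A torus of revolution with radii $R>a$ is analytic. In the usual angles,
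$$\sqrt{|K|}\,dA=\sqrt{a|\cos\theta|(R+a\cos\theta)}\,d\theta\,d\varphi .$$
Corollary 5.6 gives
$$
\lim_{n\to\infty}n\delta_n=4\pi\int_0^{\pi/2}\sqrt{a\cos\theta}\,\Big(\sqrt{\frac{R+a\cos\theta}{27}}+\sqrt{\frac{R-a\cos\theta}{80}}\Big)\,d\theta .
$$

### 7.2. Example 2: a sphere with a ruled piece

On a ruled piece, the faces need not become short as the tolerance decreases. This can reduce the error by any prescribed factor.

**Proposition 7.1.** *For every $\theta>0$ there is a $C^\infty$ embedded sphere $M$ with $\limsup n\delta_n(M)\le\theta\Lambda(M)$.*

*Proof.* Fix a nonzero $g\ge0$ in $C_c^\infty(-1,1)$. Fix a smooth $\zeta:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. For $0<\tau<1$ put
$$f(x,y)=\tau\,\zeta(x/\tau)\big(1-\zeta(x/2)\big)\,g(y/x),$$
with $f=0$ for $x\le0$. This function is smooth and is supported in the trapezoid $W=\{\tau/2\le x\le2,\ |y|\le x\}$. All implied constants below are independent of $\tau$. In particular $|\nabla f|\lesssim1$.

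Let $M_0$ bound a smooth convex body in $\{t\le0\}$ whose top face contains the square $[-3,3]^2\times\{0\}$. We take this body to be a thin coin with a rounded rim. The Cauchy–Schwarz inequality gives $27\Lambda(M_0)^2\le4\pi\cdot\text{area(rim)}$, so we can arrange $\Lambda(M_0)\le\tau$. Obtain $M$ from $M_0$ by replacing $W$ with the graph of $f$.

For $\tau\le x\le1$ we have $f=\tau g(y/x)$ and $\det D^2f=-\tau^2g'(y/x)^2/x^4$. Therefore
$$\Lambda(M)\gtrsim\tau\log(1/\tau).$$

To triangulate $W$, use the coordinates $x$ and $s=y/x$. Their coordinate rectangles are convex trapezoids. Let $j$ be a large integer.

Cut the part $\tau\le x\le1$ into $j^2$ equal intervals in $s$, and cut each long cell along a diagonal. The oscillation of $f$ on a cell is $\lesssim\tau/j^2$, and so is the interpolation error.

Cut each of the two end pieces into a uniform $j\times j$ grid in $(x,s)$. In each cell, join an interior point to all nodes on the boundary. On the end pieces, $f/\tau$ is a fixed smooth function of $(x,y)/\tau$ and of $(x,y)$, respectively. The error is therefore again $\lesssim\tau/j^2$. In total we have used $\lesssim j^2$ vertices.

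By Theorem 4.2, for large $j$ the surface $M_0$ has an inscribed polyhedron with at most $j^2$ vertices and distance at most $2\tau/j^2$. Let $B$ be the convex hull of its vertices and the corners of the square. The body bounded by $M_0$ contains $B$ and lies within $2\tau/j^2$ of it. Hence $d_H(\partial B,M_0)\le2\tau/j^2$.

Insert the lifted triangulation of $W$ in the top face of $B$, and triangulate the remaining flat pieces without new vertices. The result is embedded, because $f\ge0$ and $f=0$ on $\partial W$. It has $\lesssim j^2$ vertices and distance $\lesssim\tau/j^2$ from $M$. Thus
$$\limsup n\delta_n(M)\lesssim\tau\lesssim\Lambda(M)/\log(1/\tau),$$
and it remains to take $\tau$ small. ∎

### 7.3. Example 3: typical $C^2$ surfaces

For convex surfaces, $C^2$ smoothness suffices for the asymptotic formula [5]. For non-convex surfaces it does not. Atariah, Rote and Wintraecken [1] showed that moving the vertices off a quadratic saddle improves the approximation. We obtain a similar effect with vertices on the surface, by adding a ripple that is small in $C^2$.

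**Lemma 7.2.** *Let $b$ be indefinite and let $\kappa>0$. There are a rational basis $e$ and a smooth function $\psi$ with periods $e_1,e_2$ such that*
$$\|D^2\psi\|_\infty<\kappa,\qquad E(q_b+\psi,e)<1,\qquad|Q_e|^{-1}<0.999\,\lambda(b).$$

*Proof.* Choose linear coordinates with $q_b=xy$, and measure areas in these coordinates. Put
$$e_1=(3,\,1.308),\qquad e_2=(5,\,-0.808),\qquad g(x)=-\tfrac1{16}\operatorname{dist}(x,\mathbb Z)^2 .$$
Then $|Q_e|=8.964$ and $-\frac1{64}\le g\le0$. The function $xy+g(x)$ is affine in $y$, so it suffices to bound its error on edges.

The sides and the diagonal have integer abscissas at their endpoints. Let $\xi$ be the abscissa measured from the midpoint of such an edge. The signed errors are as follows.

- Along $e_1$, the error is $0.436\xi^2-0.981+g$, which lies in $[-1,0]$.
- Along $e_1+e_2=(8,0.5)$, it is $\xi^2/16-1+g$. This lies in $[-1,0]$, because the midpoint has integer abscissa and so $g\ge-\xi^2/16$.
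- Along $e_2$, it is $1.01-0.1616\xi^2+g$. This is at least $-\frac1{64}$, and it is less than $1$ when $|\xi|\ge\frac12$. It is also less than $1$ when $|\xi|\le\frac12$, because then
$$0.1616\xi^2-g=0.1616\xi^2+\tfrac1{16}\big(\tfrac12-|\xi|\big)^2\ge\frac14\cdot\frac{0.1616\cdot0.0625}{0.1616+0.0625}>0.011 .$$

Every other edge has a vector $se_1+te_2$ with $|s|,|t|\le\frac12$. For such a vector, $|xy|=|3.924s^2+4.116st-4.04t^2|\le3.02$. The error is then at most $0.755+\frac1{64}$. We conclude that $E(xy+g,e)\le1$.

Replace $g$ by a nearby smooth function of period $1$, so that $E<1.0001$. With $\theta^2=0.9999$, replace $e$ by $\theta e$ and put $\psi=\theta^2g(x/\theta)$. Now $E<1$ and $|Q_e|>8.96>\sqrt{80}/0.999$.

The coordinates $(x,y)$ may be replaced at the outset by $(ax,y/a)$ with $a$ arbitrarily small. This makes $D^2\psi$ arbitrarily small in the original variables. Finally, approximate $e$ by a rational basis, keeping $\psi$ fixed as a function of the lattice coordinates. ∎

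We combine this lemma with a category argument, of the kind used for convex bodies by Gruber and Kenderov [12]. Fix a closed connected orientable smooth surface $S$. Let $\mathcal E$ be the set of its $C^2$ embeddings in $\mathbb R^3$ that have $K<0$ somewhere. This is an open subset of $C^2(S,\mathbb R^3)$, so it is a Baire space.

**Proposition 7.3.** *For a residual set of surfaces in $\mathcal E$,*
$$\liminf_{n\to\infty} n\delta_n\le\Lambda_++0.999\,\Lambda_-<\Lambda=\limsup_{n\to\infty} n\delta_n .$$

*Proof.* Define
$$
\begin{aligned}
U_j&=\{M\in\mathcal E:\ n\delta_n<\Lambda_++0.999\Lambda_-+1/j\ \text{ for some }n\ge j\},\\
V_j&=\{M\in\mathcal E:\ n\delta^*_{2n-2\chi}>\Lambda-1/j\ \text{ for some }n\ge j\},
\end{aligned}
$$
for $j\ge4$. The quantities $\Lambda_\pm$ are continuous on $\mathcal E$. Moving the vertices with the embedding shows that $\delta_m^*$ is continuous. It also shows that $\delta_n$ is upper semicontinuous, since a small motion of the vertices keeps a polyhedron embedded. Hence $U_j$ and $V_j$ are open.

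The set $V_j$ is dense by Lemma 3.4 and Theorem 5.5. By (3.1) and Theorem 4.2, every surface in $\bigcap_j(U_j\cap V_j)$ has the stated property. It remains to prove that $U_j$ is dense.

Take a smooth $M\in\mathcal E$ and a smooth triangulation $r$. Then fix small $\kappa,\eta>0$. Run Algorithm 1, using the pairs $(e,\psi)$ of Lemma 7.2 near points with $K<0$, and the bases of Lemma 4.1 with $\psi=0$ near all other points. Enlarge $L$ so that $\max\|b\|+\kappa+1\le L^2/2$. As in (4.2), the number of vertices is at most
$$h^{-2}\big(\Lambda_++0.999\Lambda_-+\eta|X|+o(1)\big).$$

On each patch $\sigma$ put $w(z)=h^2\phi(z)\psi_\sigma(z/h)$. Here $\phi$ is a smooth cutoff with values in $[0,1]$ that is supported in the interior of $\sigma$, equals $1$ on the large cells, and satisfies $|D^i\phi|\lesssim h^{-i/2}$ for $i=1,2$. Then
$$w=O(h^2),\qquad Dw=O(h),\qquad\|D^2w\|_\infty\le\kappa+o(1).$$
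The map $\tilde r=r+w\nu$ parametrizes a smooth normal graph $\tilde M$ over $M$. Its $C^2$ distance from $M$ is at most $C\kappa+o(1)$, where $C$ depends only on $M$ and $r$.

By (W2), the interpolant $\tilde r_h$ is an embedding for small $h$. The normal of $\tilde M$ differs from $\nu$ by $O(h)$, and $\tilde r_h-\tilde r=O(h^2)$. Inequality (2.1) holds on $\tilde M$ with a constant independent of $h$. Therefore (4.3) becomes
$$\operatorname{dist}(\tilde r_h(z),\tilde M)\le\operatorname{err}(q_{b(z)}+w,T)+o(h^2).$$
The right side is at most $h^2$ for small $h$. On large cells this follows from the periodicity of $\psi_\sigma$ and the bound $E<1$. On small cells it follows from the choice of $L$.

The surfaces $\tilde M$ have tubular neighbourhoods of a fixed width. The projection argument of Theorem 4.2 then gives $d_H(\tilde r_h(X),\tilde M)\le h^2$. Since $\Lambda_\pm$ are continuous, $\tilde M\in U_j$ when $\kappa$, $\eta$ and then $h$ are small. Smooth embeddings are dense in $\mathcal E$, so $U_j$ is dense. ∎

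## 8. Conclusion

We have found the exact asymptotics of the best inscribed polyhedral approximation for all closed analytic surfaces and for generic $C^3$ surfaces. The constants agree with those of the osculating quadrics. On saddle regions the reason is a cancellation between adjacent faces, since individual faces can do much better. For any prescribed loss in the constant, Algorithm 1 attains the bound with faces of bounded aspect ratio.

Two questions remain open. The first is the exact constant on ruled pieces, such as Fejes Tóth's hyperboloid; Proposition 7.1 shows that $\Lambda$ is not always the answer there. The second is the constant when the vertices may leave the surface, where the error at the midpoint of an edge also depends on the offsets of its endpoints.

## Appendix A. Proof of Lemma 3.4

The first part is the classical Monge–Salmon–Cayley argument. Suppose that $M$ is analytic and that its flecnodal saddle points have positive area. In some graph chart, there is then an analytic unit vector field $a$ with $D^2f(a,a)=0$ for which $D^3f(a,a,a)$ vanishes on a set of positive area. By analyticity it vanishes on a disc.

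Let $c(s)$ be an integral curve of $a$ in this disc. Differentiating $D^2f(\dot c,\dot c)=0$ gives $D^2f(\dot c,\ddot c)=0$. For a nondegenerate form in the plane, the only vectors orthogonal to a nonzero null vector are its multiples. Hence $\ddot c$ is parallel to $\dot c$, and it vanishes because $|\dot c|=1$. It follows that $f\circ c$ is affine, so $M$ contains a segment of a line.

Consider the points of this line that have a neighbourhood in the line contained in $M$. They form an open set. This set is also closed, because $M$ is closed and is locally the zero set of an analytic function. So $M$ contains the whole line, which contradicts compactness.

For the second part, we first show that embeddings with analytic image are dense. Approximate a given embedding by a smooth one. On a closed tubular neighbourhood, approximate its signed distance function by a polynomial, in $C^l$ with $l$ as large as needed. By the implicit function theorem, the zero set of the polynomial in this neighbourhood is an analytic surface. It is a normal graph with small $C^l$ norm.

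Now fix a smooth area measure on the abstract surface. For a $C^k$ embedding, let $B_j$ be the set of flecnodal points with $K\le-1/j$. This set is compact. By compactness of the set of unit directions, any open set containing $B_j$ also contains the corresponding set for all $C^3$-close embeddings. The condition $\operatorname{area}(B_j)<1/j$ is therefore open, and it is dense by the first part.

The sets $B_j$ increase with $j$. If the condition holds for all $j$, they all have area zero, which is Assumption 3.3. ∎
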